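\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{const}[thm]{Construction}
\newtheorem{q}[thm]{Question}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\rr}{\operatorname{rr}}
\newcommand{\Sq}{\operatorname{Sq}}

\title[Roots of unity and vector bundles on $\CP^n$]{Roots of unity and the classification of vector bundles on $\CP^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

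\begin{document}
\maketitle

\begin{abstract}
To two rank $r$ topological vector bundles on $\CP^n$ with the same Chern classes we attach a family of invariants in $\Q/\Z$. These invariants complete the classification when $n-r\le 2$. In any rank, they complete it at every odd prime $p$ with $n-r\le p^2-p-2$.

For algebraic bundles, we prove that the exponentials of the invariants are explicit products of determinants of maps on sheaf cohomology. This yields the formula that Opie asked for in the case of her invariant $\rho$ of rank $3$ bundles on $\CP^5$. It also obstructs algebraization. The Rees bundle at an odd prime $p$ is not algebraic over any field lacking the $p$-th roots of unity. Over a fixed number field, the proportion of bundles with vanishing Chern classes that are algebraic is exponentially small in $n-r$.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

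A complex topological vector bundle of rank $r$ on $\CP^n$ is a homotopy class of maps $\CP^n\to BU(r)$. Its Chern classes determine its class in $K$-theory, and they determine the bundle itself when $r=1$ or $r\geq n$. In the remaining ranks a finite ambiguity is left. These are also the ranks in which algebraic bundles are hard to find, and it is a long-standing problem whether every topological bundle on $\CP^n$ is algebraic.

\begin{q}\label{q:main}
Let $2\le r<n$. Which invariants separate rank $r$ bundles on $\CP^n$ having the same Chern classes? How are they computed on an algebraic bundle, and what values can they take there?
\end{q}

The following two cases serve as our models.

\begin{thm}[Atiyah--Rees \cite{AR}; Opie \cite{Op}]\label{thm:known}\leavevmode
\begin{enumerate}
\item Rank $2$ bundles on $\CP^3$ are classified by their Chern classes and, when $c_1$ is even, an invariant $\alpha\in\Z/2$.
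\item Rank $3$ bundles on $\CP^5$ are classified by their Chern classes and, when $3$ divides $c_1$ and $c_2$, an invariant $\rho\in\Z/3$.
\end{enumerate}
\end{thm}

The invariant $\alpha$ comes from real $K$-theory. For an algebraic bundle with $c_1=0$, Atiyah and Rees identify it with the parity of $h^0(V(-2))+h^1(V(-2))$. The invariant $\rho$ comes from topological modular forms, and Opie asks whether it too can be described by sheaf cohomology \cite[\S4.4]{Op}. Later work has concentrated on counting bundles. See \cite{Hu,CHO} for stably trivial bundles in the range $n\le 2r$, and \cite{Op2,HO} for arbitrary Chern classes in corank $1$, and in corank $2$ and odd rank.

We treat all ranks and dimensions at once. Let $\xi\in K(\CP^n)$ be the class of a rank $r$ bundle, and put $\lambda_{-1}(\xi)=\sum_{b=0}^r(-1)^b\lambda^b\xi$.

\begin{defn}\label{def:adm}
An integer matrix $m=(m_{j,t})$, indexed by $r<j\le n+1$ and $-n\le t\le 0$, is \emph{admissible} for $\xi$ if
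\begin{equation}\label{eq:adm}
\sum_{j,t}(-1)^j\,m_{j,t}\;\chi\big(\CP^n,\ \lambda_{-1}(\xi(-i))\otimes\OO(ji+t)\big)=0\qquad\text{for all }i\in\Z .
\end{equation}
\end{defn}

This amounts to $n-r+1$ linear equations in the entries of $m$. Given rank $r$ bundles $V,W$ of class $\xi$ and an admissible $m$, we define in Section~\ref{sec:def} a topological invariant
\[ e_m(V,W)\in\Q/\Z .\]
Say that $V$ and $W$ are \emph{isomorphic at $p$} if their classifying maps become homotopic in the localization $BU(r)_{(p)}$. Two bundles are isomorphic if and only if they are isomorphic at every prime.

\begin{thm}\label{thm:class}
Let $V,W$ be rank $r$ bundles on $\CP^n$ with the same Chern classes, and let $p$ be a prime. Assume that $n-r\le2$, or that $p$ is odd and $n-r\le p^2-p-2$. Then $V$ and $W$ are isomorphic at $p$ if and only if every $e_m(V,W)$ has order prime to $p$.
\end{thm}

So the $e_m$ finish the classification in coranks $1$ and $2$. In general they leave only primes of size at most about $\sqrt{n-r}$. There is no metastability hypothesis, so rank $2$ is included.

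Our main theorem computes these invariants algebraically.

\begin{const}\label{const:tau}
Let $V,W$ be algebraic bundles of rank $r$ on $\PP^n_k$ with the same Chern classes, where $k\subset\C$. Choose $a\ge1$ such that both are $a$-regular. The modules $\bigoplus_{s\ge a}H^0(V(s))$ and $\bigoplus_{s\ge a}H^0(W(s))$ have linear free resolutions \cite{EG}, and they have the same Hilbert function. Hence $V$ and $W$ are resolved by one graded bundle
\[F_\bullet,\qquad F_i=\OO(-a-i)^{\oplus b_i},\]
equipped with two differentials $\partial_V$ and $\partial_W$.

For $j>r$, both differentials make the graded exterior power $\Lambda^jF_\bullet$ exact, because $\Lambda^jV=\Lambda^jW=0$. For $t\le0$, the terms of $\Lambda^jF_\bullet(t)$ have cohomology only in degree $n$. So the finite-dimensional graded vector space
\[H^n\big(\PP^n_k,\Lambda^jF_\bullet(t)\big)\]
carries two exact differentials. Let $\tau_{j,t}(V,W)\in k^\times$ be the ratio of their Cayley determinants \cite[Appendix A]{GKZ}, computed in any one basis.
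\end{const}

\begin{thm}\label{thm:det}
For every admissible $m$,
\[\prod_{j,t}\tau_{j,t}(V,W)^{m_{j,t}}=\exp\big(\pm2\pi\sqrt{-1}\;e_m(V,W)\big),\]
with a sign depending only on $n$ and on conventions. In particular, the product is a root of unity which depends only on the topological types of $V$ and $W$.
\end{thm}

In Opie's case this gives a closed formula.

\begin{cor}\label{cor:rho}
There is a primitive cube root of unity $\omega$ with the following property. Let $V,W$ be algebraic rank $3$ bundles on $\PP^5_\C$ with the same Chern classes, where $3$ divides $c_1$ and $c_2$. Twist both so that $c_1=0$, write $c_2=3b$, and form the $\tau_{j,t}$ of the twisted bundles. Then
\[\omega^{\rho(V)-\rho(W)}=\frac{(\tau_{4,-2}\,\tau_{4,-4})^{b+1}}{\tau_{4,-3}^{\,2b+11}\;\tau_{5,-3}^{\,26}\;\tau_{6,-3}^{\,13}} .\]
\end{cor}

Thus differences of $\rho$ naturally take values in $\mu_3$. The answer is a determinant rather than a dimension for a reason; see Remark~\ref{rmk:dim}.

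Determinants lie in the ground field, and this restricts the values that algebraic bundles can take. Let $J\to\PP^n$ be the Jouanolou device, that is, the complement of the incidence divisor in $\PP^n\times(\PP^n)^\vee$. It is an affine variety, and $J(\C)\simeq\CP^n$. Call a topological bundle \emph{motivic over $k$} if it underlies an algebraic bundle on $J_k$. A bundle that is algebraic on $\PP^n_k$ is motivic over $k$.

The standard candidates for non-algebraic bundles are the Rees bundles $\xi_p$ \cite{Rees}. The bundle $\xi_p$ is a nontrivial rank $2$ bundle on $\CP^{2p-1}$ with vanishing Chern classes, pulled back from an element of order $p$ in $\pi_{4p-2}BU(2)$. Asok, Fasel and Hopkins \cite{AFH} prove that $\xi_p$ is motivic over $\C$, by a construction that uses a primitive $p$-th root of unity. Asok, Bachmann and Hopkins \cite{ABH} have since announced that every bundle on $\CP^n$ is motivic over $\C$. We show that the roots of unity cannot be avoided.

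Let $\mathcal P(q)$ be the set of odd primes $p$ with $2p-2\le q\le p^2-p-2$. By Bertrand's postulate it is nonempty for $q\geq8$.

\begin{thm}\label{thm:fields}
Let $2\le r<n$ and $k\subset\C$.
\begin{enumerate}
\item Let $p$ be an odd prime with $n-r\le p^2-p-2$ and $\mu_p\not\subset k$. Any two rank $r$ bundles on $\CP^n$ that are motivic over $k$ and have the same Chern classes are isomorphic at $p$.
\item If $p$ is odd and $\mu_p\not\subset k$, then $\xi_p$ is not motivic over $k$. If $\mu_3\not\subset k$, then the rank $3$ bundles on $\CP^5$ that are motivic over $k$ are determined by their Chern classes.
\item Some rank $r$ bundle on $\CP^n$ with vanishing Chern classes is motivic only over fields that contain $\mu_p$ for all $p\in\mathcal P(n-r)$. Such a field has degree at least $\exp\big((\tfrac12+o(1))(n-r)\big)$ over $\Q$.
\item Let $k$ be $\R$ or a fixed number field. Among rank $r$ bundles on $\CP^n$ with vanishing Chern classes, the proportion that are motivic over $k$ is at most $\exp\big(-(\tfrac12+o(1))(n-r)\big)$.
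\end{enumerate}
The terms $o(1)$ refer to $n-r\to\infty$ and are uniform in $r$.
\end{thm}

We do not decide whether some topological bundle on $\CP^n$ fails to be algebraic over $\C$. Subsection~\ref{subsec:question} explains what our formula says about that problem.

Several of the ideas we use have earlier sources. The numbers $e_m$ are instances of the complex $e$-invariant of Adams \cite{Adams}, which Switzer \cite{Sw} already applied to rank $2$ bundles on $\CP^n$. The use of Weiss calculus to study unstable bundles is due to Hu \cite{Hu}. Theorem~\ref{thm:det} is in the spirit of Deligne's Riemann--Roch theorem for the determinant of cohomology \cite{De}, and of the known link between the $e$-invariant and torsion in the algebraic $K$-theory of $\C$ (see \cite{JW}). That a field of definition should constrain a homotopy class is the theme of Sullivan's Galois symmetry \cite{Su}.

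\subsection{Paper outline}
Section~\ref{sec:def} defines $e_m$ and relates it to stable homotopy. Section~\ref{sec:det} proves Theorem~\ref{thm:det}, together with a version on $J$. Section~\ref{sec:class} proves Theorem~\ref{thm:class} and does not depend on Section~\ref{sec:det}. Section~\ref{sec:app} proves Corollary~\ref{cor:rho} and Theorem~\ref{thm:fields}.

\subsection{Conventions}
\begin{itemize}
\item Throughout, $2\le r<n$, $q=n-r$ and $X=\CP^n$. We write $T$ for the tangent bundle of $X$ and $h=c_1(\OO(1))$. Chern classes of bundles on $X$ are identified with integers.
\item $K^*$ denotes topological $K$-theory and $K_*$ denotes algebraic $K$-theory, except in Lemma~\ref{lem:HS}, where $K_0$ is topological $K$-homology.
\item For a matrix $m$, put $m_j=\sum_t m_{j,t}[\OO(t)]$. The classes $[\OO(t)]$ with $-n\le t\le0$ form a basis of $K^0(X)$.
\item We use the Hasse principle \cite[Ch.~II, \S5]{HMR}: two maps from a finite complex to a simply connected space of finite type are homotopic if they are homotopic after localizing at each prime.
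\end{itemize}

\section{Defining a $\Q/\Z$-valued invariant}\label{sec:def}

The goal of this section is to define $e_m(V,W)$. A rank $r$ structure on the stable class $\xi$ gives two families of trivializations: those of $\lambda^j\xi$ in $K$-theory for $j>r$, and those of $c_l(\xi)$ in cohomology for $l>r$. The invariant compares the two families.

\subsection{Admissibility and Riemann--Roch}
Let $x\in K^0(BU)$ be the universal class, normalized to have rank $r$, and write $\lambda^j=\lambda^j(x)$. For $j>r$ this class vanishes on $BU(r)$. We may therefore write
\begin{equation}\label{eq:P}
\ch\lambda^j=\sum_{l>r}P_{jl}\,c_l,\qquad P_{jl}\in\Q[[c_1,c_2,\dots]] .
\end{equation}
Let $A_{jl}\in H^*(X;\Q)$ be the value of $P_{jl}$ on $\xi$. For $r<l\le n+1$, define $a_l(m)\in\Q$ by requiring that $a_l(m)h^{n+1-l}$ be the component of degree $2(n+1-l)$ of
\[\sum_j\ch(m_j)\,A_{jl}\,\td(X).\]

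\begin{lem}\label{lem:adm}
The matrix $m$ is admissible if and only if $a_l(m)=0$ for all $r<l\le n+1$.
\end{lem}

\begin{proof}
Let $\ell$ be a line bundle on $S^2$ whose first Chern class $u$ generates $H^2(S^2;\Z)$. On $X\times S^2$, consider the class $\zeta=\xi+\OO(i)(\ell-1)$. Since $(\ell-1)^2=0$ and $u^2=0$,
\[\sum_j\lambda^j(\zeta)z^j=\Big(\sum_j\lambda^j(\xi)z^j\Big)\Big(1+\frac{(\ell-1)\OO(i)z}{1+\OO(i)z}\Big),\qquad c(\zeta)=c(\xi)\Big(1+\frac{u}{1+ih}\Big).\]
Put $Q(i)=c_r(\xi(-i))$, a nonzero polynomial in $i$. For $j,l>r$ we get
\[\lambda^j\zeta=(-1)^{j-1}(\ell-1)\,\OO(ji)\,\lambda_{-1}(\xi(-i)),\qquad c_l(\zeta)=(-i)^{l-r-1}Q(i)\,u\,h^{l-1}.\]
Now integrate $\sum_j\ch(m_j\lambda^j\zeta)\td(X)$ over $X\times S^2$. By the first formula, the result is minus the left side of \eqref{eq:adm}. By the second formula and \eqref{eq:P}, it is $Q(i)\sum_la_l(m)(-i)^{l-r-1}$. The lemma follows.
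\end{proof}

\subsection{Two sections and a cylinder}
For a space $Y$ over $X$ and $y\in K^{-1}(Y)$, let $\rr(y)\in H^{2n+1}(Y;\Q)$ be the component of degree $2n+1$ of $\ch(y)\td(X)$.

\begin{const}\label{const:e}
Let $Y\to X$ have two sections $s_0,s_1$. Assume that $Y$ has the homotopy type of a finite complex, and that
\begin{equation}\tag{$*$}
\text{$H^*(Y;\Q)$ is generated over $H^*(X;\Q)$ by classes of odd degree.}
\end{equation}
Then $s_0^*=s_1^*$ on rational cohomology. Form $C$ by attaching $X\times[0,1]$ to $Y$ along $s_0$ and $s_1$. This is again a space over $X$, and there are exact sequences
\begin{gather*}
K^0(X)\xrightarrow{\delta}K^{-1}(C)\to K^{-1}(Y)\to0,\\
0\to H^{2n}(X;\Q)\xrightarrow{\delta}H^{2n+1}(C;\Q)\to H^{2n+1}(Y;\Q)\to0 .
\end{gather*}
Suppose $\rr(y)=0$, and lift $y$ to $\tilde y\in K^{-1}(C)$. Then $\rr(\tilde y)=e\cdot\delta(h^n)$ for a unique $e\in\Q$. Adding $\delta(w)$ to $\tilde y$ changes $e$ by the integer $\chi(X,w)$. We write $e(y)\in\Q/\Z$ for the class of $e$.
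\end{const}

The number $e(y)$ is additive in $y$. It is natural for maps over $X$ that respect the sections, and it is unchanged by vertical homotopies of the sections.

A \emph{test space} for $(V,W)$ is a space $Y$ as in Construction~\ref{const:e}, together with a map $Y\to BU(r)$ and a homotopy between $Y\to BU(r)\to BU$ and $Y\to X\xrightarrow{\xi}BU$. We require that $s_1$ pull the resulting rank $r$ bundle back to $V$, and that $s_0$ pull it back to $W$.

A test space gives a map of pairs $(X,Y)\to(BU,BU(r))$. For $j,l>r$, the classes $\lambda^j$ and $c_l$ lift uniquely to $(BU,BU(r))$. Since $Y$ has a section and $X$ has even cells, we have $K^0(X,Y)\cong K^{-1}(Y)$ and $H^{2l}(X,Y)\cong H^{2l-1}(Y)$. So we obtain classes
\[\kappa_j\in K^{-1}(Y),\qquad x_l\in H^{2l-1}(Y;\Z),\qquad\text{with}\quad\ch\kappa_j=\sum_{l>r}A_{jl}\,x_l .\]
Put $\kappa(m)=\sum_jm_j\kappa_j$. Then
\begin{equation}\label{eq:rr}
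\rr(\kappa(m))=\sum_{l=r+1}^{n+1}a_l(m)\,h^{n+1-l}x_l ,
\end{equation}
which vanishes for admissible $m$ by Lemma~\ref{lem:adm}.

\begin{defn}
For $m$ admissible, $e_m(V,W):=e(\kappa(m))$.
\end{defn}

\begin{lem}\label{lem:welldef}
Test spaces exist, and $e_m(V,W)$ depends only on $m$ and the isomorphism classes of $V$ and $W$.
\end{lem}

\begin{proof}
For $N>q$, let $Y_N\to X$ be the bundle of isometric embeddings $\C^N\to W\oplus\C^N$. It is the homotopy pullback of $BU(r)\to BU(r+N)$ along $W\oplus\C^N$, and it satisfies $(*)$ by the Leray--Hirsch theorem. Each component of $\operatorname{Map}(X,BU(r+N))$ has fundamental group $K^{-1}(X)=0$. Hence vertical homotopy classes of sections of $Y_N$ correspond bijectively to isomorphism classes of rank $r$ bundles of class $\xi$. In particular $Y_N$ is a test space, with $s_0$ the standard inclusion.

Any test space maps over $X$ to the homotopy pullback $X\times_{BU}BU(r)=\operatorname{colim}_NY_N$. It therefore maps to $Y_N$ for all large $N$, compatibly with the classes $\kappa_j$. The result follows by naturality.
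\end{proof}

\subsection{The frame bundle}\label{subsec:frame}
In this subsection $Y=Y_{q+1}$, whose fiber is $U(n+1)/U(r)$. Write $\gamma^l=\gamma^l(x-r)$ for the $K$-theoretic Chern classes. They satisfy $\ch\gamma^l=c_l+(\text{higher terms})$ and
\begin{equation}\label{eq:gamma}
\sum_j\lambda^jz^j=\sum_l\gamma^lz^l(1+z)^{r-l}.
\end{equation}
So for $j>r$, the class $\lambda^j$ is an integer combination of $\gamma^{r+1},\dots,\gamma^j$. The coefficient of $\gamma^j$ is $1$, and that of $\gamma^{r+1}$ is $(-1)^{j-r-1}$.

\begin{lem}\label{lem:all}
If $y\in K^{-1}(Y)$ and $\rr(y)=0$, then $e(y)=e_m(V,W)$ for some admissible $m$.
\end{lem}

\begin{proof}
By Leray--Hirsch, $H^*(Y;\Z)$ is the exterior algebra over $H^*(X;\Z)$ on $x_{r+1},\dots,x_{n+1}$. Also $x_l=0$ for $l>n+1$. The class in $K^{-1}(Y)$ defined by $\gamma^l$ has Chern character $x_l+(\text{higher terms})$. Since $H^*(Y;\Z)$ is torsion-free, $K^*(Y)$ is the exterior algebra over $K^0(X)$ on these classes \cite[\S2.5]{AH}. By \eqref{eq:gamma}, it is also the exterior algebra on $\kappa_{r+1},\dots,\kappa_{n+1}$.

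Write $y=\kappa(m)+y'$, where $y'$ is a $K^0(X)$-linear combination of products of at least three $\kappa_j$. The class $\rr(\kappa(m))$ is linear in the $x_l$, while $\rr(y')$ has exterior degree at least $3$. So both vanish. By \eqref{eq:rr} and Lemma~\ref{lem:adm}, $m$ is admissible. It remains to show that $e(y')=0$.

Choose lifts $\tilde\kappa_j$ and $\tilde x_l$ to $C$. Then $\ch\tilde\kappa_j=\sum_lA_{jl}\tilde x_l+\delta(w_j)$ for some $w_j\in H^*(X;\Q)$. The product of $\delta(w_j)$ with any odd class is zero, since odd classes vanish on $X\times[0,1]$. Lift $y'$ to $\tilde y'$ by replacing each $\kappa_j$ with $\tilde\kappa_j$. Then $\rr(\tilde y')$ is the same exterior polynomial in the $\tilde x_l$ as $\rr(y')$ is in the $x_l$. That polynomial is zero.
\end{proof}

We recall Adams's invariant \cite[\S7]{Adams}. Let $B$ be a finite spectrum and let $f\in\pi_0B$ be a torsion class. Let $z\in K^{-1}(B)$ be a class for which $\ch z$ has no component in degree $1$. Lift $z$ to the cone of $f$. The degree $1$ component of the Chern character of the lift is a rational multiple of the class of the new cell. This multiple, taken modulo $\Z$, is $e_A(f)(z)$. It is additive in $f$ and natural in $B$.

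Take $B=Y^{-T}/X^{-T}$, where the superscript denotes a Thom spectrum and $X$ is included by $s_0$. Define the \emph{difference class}
\[d\colon S^0\to X^{-T}\xrightarrow{s_1}B,\]
where the first map is the Pontryagin--Thom collapse. It is torsion because $s_1^*=s_0^*$ rationally. Let $U$ be the $K$-theory Thom class of $-T$ whose Chern character is $\td(X)$ times the cohomology Thom class. Multiplication by $U$ identifies $K^{-1}(Y)$ with $K^{-1}(B)$.

\begin{lem}\label{lem:adams}
If $\rr(y)=0$, then $e(y)=e_A(d)(yU)$.
\end{lem}

\begin{proof}
The spectrum $C^{-T}/X^{-T}$ is the cone of $s_1\colon X^{-T}\to B$, so it receives a map from the cone of $d$. The collapse map induces integration over $X$ in cohomology. Hence the Thom isomorphism carries $\delta(h^n)$ to a class that pulls back to the class of the new cell. It also carries $\rr(\tilde y)$ to the degree $1$ component of $\ch(\tilde yU)$.
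\end{proof}

\section{Computing the invariant by determinants}\label{sec:det}

In this section $S$ is either $\PP^n$ or $J$. The projection $J\to\PP^n$ is a bundle of affine spaces, so it induces isomorphisms on $K$-theory and motivic cohomology. We identify $S(\C)$ with $X$ up to homotopy. Let
\[\chi\colon K_1(S_k)\cong K_1(\PP^n_k)\to K_1(k)=k^\times\]
be the pushforward.

Suppose that a graded vector bundle $F_\bullet$ on $S_k$ has two differentials that resolve rank $r$ bundles $V$ and $W$. Let $j>r$. Locally, each resolution is homotopy equivalent to a rank $r$ bundle placed in degree $0$. Since we are in characteristic zero, each differential therefore makes $\Lambda^jF_\bullet$ exact. An exact complex gives a path in the $K$-theory space from the alternating sum of its terms to $0$. Our two paths form a loop, with class $\langle j\rangle\in K_1(S_k)$.

\begin{thm}\label{thm:general}
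For $m$ admissible, $\chi\big(\sum_jm_j\langle j\rangle\big)=\exp\big(\pm2\pi\sqrt{-1}\,e_m(V,W)\big)$, with a universal sign.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:det} assuming Theorem~\ref{thm:general}]
On bundles with cohomology only in degree $n$, the functor $H^n$ is exact and induces $(-1)^n$ times the pushforward. Over a field, the loop defined by two exact differentials corresponds under $K_1(k)=k^\times$ to the ratio of their determinants \cite[\S4]{De}. So $\chi([\OO(t)]\langle j\rangle)=\tau_{j,t}^{\pm1}$, with a sign independent of $j$ and $t$.
\end{proof}

The classes $\langle j\rangle$ and the map $\chi$ commute with extension of scalars, so we may take $k=\C$. We first prove a comparison result for any variety with two sections. We then apply it to the variety of all differentials on $F_\bullet$.

\subsection{Motivic background}
We use the following standard facts \cite{MV,PPR,Riou}.

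\begin{enumerate}
\item[(M1)] Algebraic $K$-theory and rational motivic cohomology extend to multiplicative cohomology theories on motivic spaces over $\C$. There is a multiplicative Chern character $K_i\to\prod_lH^{2l-i}(-,\Q(l))$, compatible with connecting maps. Betti realization carries these structures to their topological counterparts. A unit $v$ defines $\{v\}\in K_1$. With the usual signs, $\ch\{v\}$ is the class $[v]\in H^1(-,\Q(1))$, which realizes to the winding class of $v$.
\item[(M2)] By the projective bundle formula,
\[K_1(S)=\bigoplus_{i=0}^n[\OO(-i)]\cdot\C^\times,\qquad H^{2n+1}(S,\Q(n+1))=h^n\cdot(\C^\times\otimes\Q).\]
The Betti realization of $H^{2n}(S,\Q(n+1))$ is zero. Indeed, the only summand that could contribute is $h^n\cdot H^0(\C,\Q(1))$, which vanishes.
\item[(M3)] If $G$ is a product of general linear groups, the motivic cohomology of $BG$ is the polynomial algebra on the Chern classes over the motivic cohomology of $\C$.
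\end{enumerate}
For a motivic space over $S$ and a class $\kappa$ in its $K_1$, let $\rr(\kappa)$ be the component of $\ch(\kappa)\td(X)$ in $H^{2n+1}(-,\Q(n+1))$. Its realization is the class $\rr$ of Section~\ref{sec:def}.

\subsection{A comparison result}

\begin{prop}\label{prop:compare}
Let $Y$ be a smooth variety over $S$ with two sections $s_0,s_1$, such that $Y(\C)$ satisfies $(*)$. Let $\kappa\in K_1(Y)$ satisfy $\rr(\kappa)=0$ in motivic cohomology. Then
\[\chi(s_1^*\kappa-s_0^*\kappa)=\exp\big(2\pi\sqrt{-1}\,e(\kappa)\big).\]
\end{prop}

Here the cylinder is oriented so that $\delta(1)$ has winding number $1$ from $s_0$ to $s_1$.

\begin{proof}
By (M2), write $s_1^*\kappa-s_0^*\kappa=\sum_{i=0}^n[\OO(-i)]\{z_i\}$ with $z_i\in\C^\times$. Since $\chi(X,\OO(-i))=0$ for $1\le i\le n$, the left side of the desired formula is $z_0$.

We enlarge $Y$ so as to cancel this difference. Let $Y'=Y\times\mathbb G_m^{n+1}$, with coordinates $v_0,\dots,v_n$ on the torus. Give it the sections $s_0'=(s_0,1,\dots,1)$ and $s_1'=(s_1,z_0,\dots,z_n)$. Condition $(*)$ holds for $Y'$, and by naturality we may compute $e(\kappa)$ there. Put
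\[\kappa'=\kappa-\sum_{i=0}^n[\OO(-i)]\{v_i\}\in K_1(Y').\]
Then $s_0'^*\kappa'=s_1'^*\kappa'$. By (M1) and Hirzebruch--Riemann--Roch,
\[\rr(\kappa')=-\sum_i\chi(X,\OO(-i))\,h^n[v_i]=-h^n[v_0].\]
Restricting this identity along the two sections gives $h^n[z_0]=0$. By (M2), $z_0^N=1$ for some $N\geq1$.

Let $C'$ be the motivic space obtained by attaching a cylinder on $S$ to $Y'$ along $s_0'$ and $s_1'$. Its realization is the space of Construction~\ref{const:e}. Since $s_0'^*\kappa'=s_1'^*\kappa'$, the class $\kappa'$ lifts to some $\tilde\kappa'\in K_1(C')$. The unit $v_0^N$ equals $1$ on both sections, so it extends to a map $w\colon C'\to\mathbb G_m$ that is constant on the cylinder. The motivic class
\[\rr(\tilde\kappa')+\tfrac1Nh^n[w]\in H^{2n+1}(C',\Q(n+1))\]
vanishes on $Y'$. It therefore comes from $H^{2n}(S,\Q(n+1))$. By (M2), its realization is zero.

Now work topologically. Write $z_i=\exp(2\pi\sqrt{-1}\,\theta_i)$ with $\theta_i\in\C$. Extend $v_i$ to a continuous map $\tilde v_i\colon C'(\C)\to\C^\times$ by the formula $\exp(2\pi\sqrt{-1}\,\theta_is)$ on the cylinder, where $s\in[0,1]$. Then $\tilde\kappa=\tilde\kappa'+\sum_i[\OO(-i)]\{\tilde v_i\}$ is a topological lift of $\kappa$, and
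\[\rr(\tilde\kappa)=h^n\big([\tilde v_0]-\tfrac1N[w]\big).\]
The function $\tilde v_0^N/w$ equals $1$ on $Y'$ and winds $N\theta_0$ times along the cylinder. So $\rr(\tilde\kappa)=\theta_0\,\delta(h^n)$, and $e(\kappa)=\theta_0$ modulo $\Z$.
\end{proof}

\subsection{The variety of differentials}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $b_i$ be the rank of $F_i$, and let $G=\prod_iGL_{b_i}$. The differentials on $\bigoplus_i\C^{b_i}$ that are exact in positive degrees form a single $G$-orbit $G/H$. The stack $BH$ classifies complexes of bundles of ranks $b_i$ that resolve a vector bundle.

On $BH$, let $Q_0$ be the cokernel, which has rank $r$. For $i\geq1$, let $Q_i$ be the image of $F_i\to F_{i-1}$. The group $H$ is an extension of $L=\prod_iGL_{\operatorname{rk}Q_i}$ by a unipotent group. Hence $BL\to BH$ is a motivic equivalence. In $K_0(BH)$ we have $[Q_i]=\sum_{i'\geq i}(-1)^{i'-i}[F_{i'}]$. So the Chern classes of the $Q_i$ come from $BG$, and by (M3) the restriction from $BG$ to $BH$ is surjective in motivic cohomology. The relative motivic cohomology of $(BG,BH)$ is thus the kernel of this restriction.

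Let $x=\sum_i(-1)^i[F_i]$ on $BG$. For $l>r$, the class $c_l(x)$ lies in this kernel. For $j>r$, the alternating sum of the terms of $\Lambda^jF_\bullet$ defines a map from $BG$ to $K$-theory, representing $\lambda^j(x)$. The tautological differential gives a nullhomotopy of this map on $BH$. We obtain $\bar\lambda^j\in K_0(BG,BH)$. Because relative cohomology injects into that of $BG$, equation \eqref{eq:P} holds for $\bar\lambda^j$ in relative motivic cohomology.

Let $Y=S\times_{BG}BH$. This is a smooth variety, fibered over $S$ with fiber $G/H$. The differentials $\partial_W$ and $\partial_V$ define sections $s_0$ and $s_1$. Using $s_0$, identify $K_0(S,Y)$ with the kernel of $s_0^*$ on $K_1(Y)$, and do the same in motivic cohomology. Pulling back $\bar\lambda^j$ and $c_l(x)$ gives
\[\kappa_j\in K_1(Y),\qquad x_l\in H^{2l-1}(Y,\Q(l)),\qquad\text{with}\quad\ch\kappa_j=\sum_{l>r}A_{jl}\,x_l .\]
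So \eqref{eq:rr} holds motivically, and $\rr(\kappa(m))=0$.

By construction, $\kappa_j$ is the loop formed by two exact differentials on $\Lambda^jF_\bullet$ over $Y$: the tautological one and the pullback of $\partial_W$. Thus $s_0^*\kappa_j=0$ and $s_1^*\kappa_j=\pm\langle j\rangle$, with a universal sign.

Next we check $(*)$. The map $H^*(BG;\Q)\to H^*(BH;\Q)$ is a surjection of graded polynomial algebras, so its kernel is generated by a regular sequence. This sequence maps to zero in $H^*(X;\Q)$, because $Y$ has a section. The $E_2$-page of the Eilenberg--Moore spectral sequence for $Y(\C)$ is therefore an exterior algebra over $H^*(X;\Q)$. Its generators have odd total degree and lie in filtration $-1$, so they are permanent cycles. This proves $(*)$.

The bundle $Q_0$ now makes $Y(\C)$ a test space for $(V,W)$. Since $K^{-1}(BH)=0$, the class $\lambda^j(x)$ has only one lift to the topological $K$-theory of $(BG,BH)$. Hence $\kappa_j$ realizes to the class of the same name in Section~\ref{sec:def}. Apply Proposition~\ref{prop:compare} to $\kappa(m)$.
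\end{proof}

\begin{cor}\label{cor:ink}
If $V$ and $W$ are motivic over $k$ and have the same Chern classes, then $\exp(2\pi\sqrt{-1}\,e_m(V,W))\in k$ for every admissible $m$.
\end{cor}

\begin{proof}
Represent $V$ and $W$ by bundles on $J_k$. They have the same class in $K_0(J_k)\cong K^0(X)$. As $J_k$ is affine, $V\oplus\OO^N\cong W\oplus\OO^N$ for some $N$. Take this bundle as $F_0$ and take $F_1=\OO^N$. The two inclusions of $\OO^N$ resolve $V$ and $W$, and Theorem~\ref{thm:general} applies.
\end{proof}

\section{The invariants separate bundles}\label{sec:class}

The goal of this section is to prove Theorem~\ref{thm:class}. We first show that no information is lost on passing to a stable homotopy group. We then show that the $e$-invariant is injective on that group.

We need the following part of Toda's calculations \cite[Ch.~XIII]{Toda}.
\begin{enumerate}
\item[(T)] Localize at an odd prime $p$. Let $a\geq1$ and $0<s<2p(p-1)-2$. The stable stem $\pi^S_s$ vanishes for even $s$. The stabilization $\pi_{2a+1+s}S^{2a+1}\to\pi_s^S$ is an isomorphism if $s$ is odd or if $a\geq p$.
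\end{enumerate}

\subsection{Passing to stable homotopy}
For a Hermitian vector space $E$, let $F(E)=U(E\oplus\C^\infty)/U(E)$. Let $\mathcal L$ be the tautological line bundle on $\CP^\infty$. The first Weiss approximation of $F$ is a pointed map, natural in $E$,
\begin{equation}\label{eq:weiss}
F(E)\to\Omega^\infty\Sigma(\CP^\infty)^{E\otimes\mathcal L}.
\end{equation}
Its homotopy fiber $\Phi(E)$ is $(4\dim E)$-connected. See \cite[Theorem 7.3]{We}, \cite{Ar} and \cite[\S2]{Hu}.

Connectivity alone covers only the range $n\le2r$. Since $X$ has even cells, the following weaker property is enough.

\begin{lem}\label{lem:even}
Under the hypotheses of Theorem~\ref{thm:class}, $\pi_i\Phi(\C^r)_{(p)}=0$ for all even $i\le2n$.
\end{lem}

\begin{proof}
If $q\le2$, then $2n\le4r$ and the claim follows from connectivity. So let $p$ be odd and $q\le p^2-p-2$.

For $a\geq r$, the inclusion $\C^a\subset\C^{a+1}$ induces a map on each side of \eqref{eq:weiss}. The homotopy fibers of these two maps are $S^{2a+1}$ and $\Omega^\infty\Sigma^\infty S^{2a+1}$. By connectivity, the induced map between the fibers is an isomorphism on $\pi_{2a+1}$. It is therefore the stabilization map, up to sign. If $\Psi_a$ denotes its homotopy fiber, we have a fiber sequence
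\[\Psi_a\to\Phi(\C^a)\to\Phi(\C^{a+1}).\]

Let $i\le2n$ be even and put $s=i-2a$. Then $s\le2q<2p(p-1)-2$. By (T), stabilization is surjective at $p$ in the even stem $s$ and injective in the odd stem $s-1$. So $\pi_i(\Psi_a)_{(p)}=0$. Since $\pi_i\Phi(\C^a)=0$ for large $a$, the lemma follows by downward induction on $a$.
\end{proof}

Let $Y$, $B$ and $d$ be as in Subsection~\ref{subsec:frame}. Apply \eqref{eq:weiss} to the fibers of $W$. This gives a fiberwise pointed map from $Y$ to the fiberwise infinite loop space of the spectra $\Sigma(\CP^\infty)^{W_x\otimes\mathcal L}$. Take its adjoint and pass to spectra of sections over $X$. By Atiyah duality, the result is a map
\[g\colon B\to\Sigma Z,\qquad Z=(X\times\CP^\infty)^{W\otimes\mathcal L-T}.\]
The class $g_*d\in\pi_{-1}Z$ is the vertical homotopy class of the image of $s_1$. The spectrum $Z$ has finitely many cells in each dimension. All of them have even dimension at least $-2q$, and exactly one has dimension $-2q$.

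\begin{prop}\label{prop:stable}
Under the hypotheses of Theorem~\ref{thm:class}, if $g_*d$ vanishes at $p$, then $V$ and $W$ are isomorphic at $p$.
\end{prop}

\begin{proof}
Localize fiberwise at $p$. Regard $s_0$ and $s_1$ as sections of the bundle with fibers $F(W_x)$. By assumption, they become vertically homotopic after applying \eqref{eq:weiss}. The obstructions to lifting this homotopy lie in $H^i(X;\pi_i\Phi(\C^r)_{(p)})$. These groups vanish by Lemma~\ref{lem:even}.
\end{proof}

\subsection{Detection by the $e$-invariant}
The next lemma is a standard consequence of the Hattori--Stong theorem. We include the argument.

\begin{lem}\label{lem:HS}
Let $Z'$ be a finite spectrum with even cells, and let $f\in\pi_{-1}Z'=\pi_0\Sigma Z'$. Suppose that every value $e_A(f)(z)$ has order prime to $p$. Then $f$ has filtration at least $3$ in the $p$-local Adams--Novikov spectral sequence.
\end{lem}

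\begin{proof}
Let $D=Z'\cup_fe^0$. Choose $w_0\in H_0(D;\Q)$ that maps to the generator of $H_0(S^0;\Z)$. The homomorphism
\[K^0(D)\to\Q/\Z_{(p)},\qquad z\mapsto\langle\ch_0z,w_0\rangle,\]
descends to $K^0(Z')$. By hypothesis it vanishes on the kernel of $\ch_0\colon K^0(Z')\to H^0(Z';\Q)$. The image of $\ch_0$ is a lattice, so the homomorphism is given by pairing with some $w_1\in H_0(Z';\Q)$. Then $w=w_0-w_1$ pairs $p$-integrally with all of $K^0(D)$. Hence $w$, viewed in $\pi_0D\otimes\Q$, maps into $K_0(D)_{(p)}$.

The spectrum $MU\wedge D$ is a wedge of suspensions of $MU$. By the Hattori--Stong theorem \cite{Hat}, the Hurewicz map $MU_0(D)\to K_0(MU\wedge D)$ is therefore a split injection. The image of $w$ in the target is $p$-integral, since it comes from $K_0(D)_{(p)}$. So $w$ lies in $MU_0(D)_{(p)}$. It is primitive because it is rationally spherical. Thus it splits the sequence of comodules
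\[0\to MU_*Z'\to MU_*D\to MU_*S^0\to0\]
at $p$, and $f$ has filtration at least $2$. Since $MU_*Z'$ is even, the $2$-line vanishes in odd stems.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
Suppose first that $V$ and $W$ are isomorphic at $p$. The argument of Lemma~\ref{lem:welldef} shows that $s_0$ and $s_1$ are homotopic after fiberwise localization. So $d$ has order prime to $p$. By Lemma~\ref{lem:adams}, so does each $e_m(V,W)$.

Conversely, suppose that every $e_m(V,W)$ has order prime to $p$. As $B$ is finite, $g$ factors through $\Sigma Z'$ for some skeleton $Z'$ of $Z$ of positive dimension. We have $\pi_{-1}Z'=\pi_{-1}Z$. Put $f=g_*d$. By naturality and Lemmas~\ref{lem:adams} and~\ref{lem:all}, each value $e_A(f)(z)=e_A(d)(g^*z)$ equals some $e_m(V,W)$. By Lemma~\ref{lem:HS}, $f$ has Adams--Novikov filtration at least $3$. By Proposition~\ref{prop:stable}, it suffices to show that $f=0$ at $p$.

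Filter $Z'$ by its cells. In stem $-1$, the $E_2$-page for $Z'$ is then assembled from the $E_2$-page for the sphere in stems at most $2q-1$.

If $p$ is odd, then $q\le p^2-p-2$ under either hypothesis. The $E_2$-page for the sphere vanishes in filtration at least $2$ in all stems below $2p(p-1)-2$ \cite[\S4.4]{Ra}. So $f=0$ at $p$.

Now let $p=2$, so that $q\le2$. In stems at most $3$, the only nonzero class of filtration at least $3$ for the sphere is the one detecting $\eta^3=4\nu$ \cite[\S4.4]{Ra}. This settles $q=1$. For $q=2$, it shows that $f$ is either zero or $\eta^3$ on the bottom cell $S^{-4}$ of $Z$. We show that the latter class is zero too.

Let $\mathbf u$ be the mod $2$ Thom class of $Z$, and let $v=c_1(\mathcal L)$. Then
\[\Sq^2\mathbf u=\big((c_1+n+1)h+rv\big)\mathbf u .\]
If this is nonzero, then $\eta$ vanishes on the bottom cell and we are done. Otherwise $r$ and $n=r+2$ are even, $c_1$ is odd, and the $(-2)$-skeleton of $Z$ is a wedge of spheres. Consider the $0$-cell dual to $hv\mathbf u$. We have $\Sq^2(h\mathbf u)=h^2\mathbf u$ and $\Sq^2(v\mathbf u)=v^2\mathbf u$, so this cell attaches trivially to the $(-2)$-spheres. The coefficient of $hv\mathbf u$ in $\Sq^4\mathbf u=c_2(W\otimes\mathcal L-T)\mathbf u$ is $(r-1)c_1-r(n+1)$, which is odd. So the cell attaches to $S^{-4}$ by an odd multiple of $\nu$. Thus $\nu$, and with it $\eta^3$, vanishes on the bottom cell at $2$.
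\end{proof}

\section{Applications}\label{sec:app}

\subsection{Formulas for $\rho$ and $\alpha$}
The group $\pi_{2n}BU(r)$ acts on rank $r$ bundles over $X$ by modifying them on the top cell \cite[Construction 1.6]{Op}. For $\beta\in\pi_{2n}S^{2r+1}$, let $\sigma_\beta$ be the composite of $\beta$ with the fiber inclusion $S^{2r+1}=U(r+1)/U(r)\to BU(r)$. Let $e_\C(\beta)\in\Q/\Z$ be the complex $e$-invariant of $\beta$.

\begin{lem}\label{lem:top}
For $m$ admissible, $e_m(\sigma_\beta W,W)=\pm\mu(m)\,e_\C(\beta)$, where
\[\mu(m)=\sum_{j,t}(-1)^{j-r-1}m_{j,t}\]
and the sign depends only on $r$ and $n$.
\end{lem}

\begin{proof}
We may take $s_1$ to agree with $s_0$ outside a small disc. On the disc, we may take it to be given by $\beta$, mapping into the bottom sphere $S^{2r+1}$ of the fiber of $Y$. Then $d$ is $\beta$ on the bottom cell of $B$. On $S^{2r+1}$, the class defined by $\gamma^{r+1}$ restricts to a generator of $K^{-1}$, and those defined by the higher $\gamma^l$ restrict to zero. By \eqref{eq:gamma}, $\kappa(m)$ restricts to $\mu(m)$ times this generator. Now use Lemma~\ref{lem:adams} and the naturality of $e_A$.
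\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rho}]
Let $\xi$ have rank $3$, with $c_1=0$ and $c_2=3b$. Define $m$ by
\[m_4=(b+1)\big([\OO(-2)]+[\OO(-4)]\big)-(2b+11)[\OO(-3)],\]
\[m_5=-26[\OO(-3)],\qquad m_6=-13[\OO(-3)].\]
We check that $m$ is admissible. With $Q(i)=c_3(\xi(-i))$, expanding in Chern roots gives
\begin{align*}
\ch\lambda_{-1}(\xi(-i))&=-Q(i)\,h^3e^{-3ih/2}\Big(1+\frac{i^2-2b}{8}h^2\Big),\\
\td(X)&\equiv e^{3h}\big(1-\tfrac14h^2\big)\pmod{h^3},\\
\sum_j(-1)^je^{jih}\ch(m_j)&\equiv e^{(4i-3)h}\big(4+(b+1-13i^2)h^2\big)\pmod{h^3}.
\end{align*}
So the left side of \eqref{eq:adm} is $-Q(i)$ times the coefficient of $h^2$ in
\[e^{5ih/2}\Big(1+\frac{i^2-2b-2}{8}h^2\Big)\big(4+(b+1-13i^2)h^2\big).\]
This coefficient is $\frac{25}{2}i^2+\frac12(i^2-2b-2)+b+1-13i^2=0$. Also $\mu(m)=-9+26-13=4$.

Let $\alpha_1\in\pi_{10}S^7$ have order $3$. Its complex $e$-invariant has order $3$ \cite{Adams}. By Lemma~\ref{lem:top}, the element $\sigma=\sigma_{\alpha_1}$ acts nontrivially, so it generates $\pi_{10}BU(3)\cong\Z/3$.

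By \cite[Theorem 1.7 and \S4.3]{Op}, we have $V\cong(s\sigma)W$ for some $s\in\Z/3$, and $\rho(V)-\rho(W)=s\epsilon$ for a fixed $\epsilon\in(\Z/3)^\times$. The action on the top cell commutes with twisting by line bundles. For the twisted bundles, Lemma~\ref{lem:top} therefore gives $e_m=\pm4s\,e_\C(\alpha_1)$. Now apply Theorem~\ref{thm:det}.
\end{proof}

\begin{rmk}
For rank $2$ bundles on $\PP^3$ with $c_1=0$, take $m_3=3[\OO(-2)]$ and $m_4=2[\OO(-2)]$. Admissibility reduces to the vanishing of the coefficient of $h$ in $e^{2ih}(2e^{ih}-3)$, and $\mu(m)=1$. Since $e_\C(\eta)=\frac12$, the same argument gives
\[(-1)^{\alpha(V)-\alpha(W)}=\tau_{3,-2}^{\,3}\,\tau_{4,-2}^{\,2}.\]
\end{rmk}

\begin{rmk}\label{rmk:dim}
Let $\bar V$ be the algebraic bundle obtained from $V$ by conjugating coefficients. Corollary~\ref{cor:rho} gives $\rho(\bar V)-\rho(\bar W)=-(\rho(V)-\rho(W))$. So if $\rho(V)\ne\rho(W)$, then conjugation changes the $\rho$-invariant of $V$ or of $W$. Conjugation preserves the dimensions of the cohomology groups of all twisted Schur powers. A formula for $\rho$ in terms of such dimensions, like that of Atiyah and Rees for $\alpha$, can therefore exist only if Chern classes already determine $\rho$ on algebraic bundles.
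\end{rmk}

\subsection{Fields of definition}
To apply Corollary~\ref{cor:ink}, we need a supply of topological bundles. The classes used below are those of \cite{Rees} and \cite[\S3]{CHO}, extended to the ranks and dimensions we require.

\begin{lem}\label{lem:many}
If $p\in\mathcal P(q)$, then $[X,(U/U(r))_{(p)}]$ has at least $p$ elements.
\end{lem}

\begin{proof}
Localize at $p$. Let $R$ be the least multiple of $p$ with $R\geq r$, and let $n'=R+p-1$. Then $n'\le r+2p-2\le n$. For $s\in\Z/p$, consider
\[f_s\colon\CP^{n'}\to S^{2n'}\xrightarrow{s\alpha_1}S^{2R+1}\to U/U(R).\]
Since $p$ divides $R$, the operation $P^1$ vanishes on the bottom mod $p$ class of $U/U(R)$, and also on $h^R$. The functional operation $P^1_{f_s}$ on the bottom class is therefore defined, with no indeterminacy. As $P^1$ detects $\alpha_1$, its value is $s$ times a fixed generator of $H^{2n'}(\CP^{n'};\Z/p)$. So the $f_s$ are pairwise non-homotopic. It suffices to lift each of them to $U/U(r)$ and extend over $X$.

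Let $M=U(b)/U(a)$ with $\max(p,r)\le a<b\le\infty$. We claim that $\pi_iM$ is torsion-free for odd $i<2n$. For a sphere this follows from (T), as the stems involved are even and at most $2q-2$. The general case follows by induction on $b$, because the even-degree homotopy groups of odd spheres are finite.

Consequently, any map $\CP^l\to M$ with $l\le n$ extends over $X$. Indeed, $M$ is rationally a product of odd Eilenberg--Mac Lane spaces, so the map is rationally null. The obstruction to extending over the next cell is then a torsion element of a torsion-free group.

Suppose $r\geq p$. The obstruction to lifting $S^{2n'}\to U/U(R)$ to $U/U(r)$ is a torsion element of $\pi_{2n'-1}(U(R)/U(r))$, so it vanishes. Extend the resulting map over $X$, taking $M=U/U(r)$.

Suppose $r<p$, so that $R=p$. Extend $\CP^{n'}\to S^{2p+1}$ over $X$, taking $M=S^{2p+1}$. The map $S^{2p+1}\to U/U(p)$ lifts to $U/U(r)$, because $\pi_{2p}(U(p)/U(r))=0$. This vanishing holds since $S^{2a+1}$ has no $p$-torsion below degree $2p+2$ when $a\geq2$.
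\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fields}]
(1) By Corollary~\ref{cor:ink}, each $\exp(2\pi\sqrt{-1}\,e_m(V,W))$ is a root of unity in $k$. Its order is therefore prime to $p$. Apply Theorem~\ref{thm:class}.

(2) The bundle $\xi_p$ is nontrivial, and it is trivial at all primes other than $p$. So it is nontrivial at $p$. Its corank is $2p-3\le p^2-p-2$, and we apply (1) to $\xi_p$ and the trivial bundle. Two rank $3$ bundles on $\CP^5$ with the same Chern classes differ by the action of $\pi_{10}BU(3)\cong\Z/3$ \cite{Op}. So they are isomorphic at all primes other than $3$, and (1) handles the prime $3$.

(3) and (4). Since $K^{-1}(X)=0$, the bundles with vanishing Chern classes are in bijection with $[X,U/U(r)]$. The same holds after localization. The map
\[[X,U/U(r)]\to\prod_p\,[X,(U/U(r))_{(p)}]\]
is injective by the Hasse principle. The factors are finite, and almost all of them are points. The map is surjective by the arithmetic square, because every map from $X$ to $U/U(r)$ is rationally null.

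By Lemma~\ref{lem:many}, some bundle is nontrivial at every $p\in\mathcal P(q)$. By (1), any field over which it is motivic contains $\mu_p$ for all these $p$. Such a field has degree at least $\prod_{p\in\mathcal P(q)}(p-1)$.

Likewise, a bundle with vanishing Chern classes that is motivic over $k$ is trivial at each $p\in\mathcal P(q)$ with $\mu_p\not\subset k$. The proportion of such bundles is at most the product of $1/p$ over these primes. If $k$ is $\R$ or a fixed number field, only finitely many primes have $\mu_p\subset k$.

Finally, $\sum_{p\in\mathcal P(q)}\log p$ and $\sum_{p\in\mathcal P(q)}\log(p-1)$ are both asymptotic to $q/2$, by the prime number theorem.
\end{proof}

\subsection{Algebraization over $\C$}\label{subsec:question}
Over $\C$, the theorem of \cite{AFH} together with Theorems~\ref{thm:class} and~\ref{thm:general} shows that products of order divisible by any given odd prime occur on Jouanolou devices. On $\PP^3$ the value $-1$ occurs, by \cite{AR}. We know of no other nontrivial value on a projective space.

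\begin{q}
Can the product in Theorem~\ref{thm:det} have order divisible by an odd prime, for algebraic bundles on $\PP^n_\C$?
\end{q}

In an example, at least one of the two bundles would not be defined over $\R$. A negative answer, which would be an identity among the determinants $\tau_{j,t}$, would show that the Rees bundles at odd primes are not algebraic.

\end{document}
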